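\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{times,amssymb,amsmath,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^{N-1}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\capp}{\mathrm{cap}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\numberwithin{equation}{section}

\title{Sharp isocapacitary inequalities for polyharmonic operators\\ and optimal small holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that concentric balls minimize the polyharmonic capacity of order $m$ among all condensers in $\R^N$ with prescribed volumes, for every $m\geq2$ and every $N>2m$. This extends the classical theorem of Szeg\H{o} to arbitrary order. In the whole space we find the best constant in the isocapacitary inequality, and show that almost optimal sets are close to balls. As a consequence, we obtain the sharp lower bound, in terms of the volume of a small hole, for the variation of a simple eigenvalue of $(-\Delta)^m$ whose eigenfunction does not vanish near the hole. The bound holds for both Dirichlet and Navier conditions on the external boundary, and only asymptotically round holes attain it. Symmetrization is replaced by conformal deformations of concentric spheres, which on average preserve volumes and decrease the energy of every non-radial function. For the biharmonic operator the condenser inequality is proved in all dimensions $N\geq2$.
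\end{abstract}

\section{Introduction}

This paper determines which holes of a given volume have the least effect on the polyharmonic operator $(-\Delta)^m$, $m\geq2$. Given a smooth bounded domain $\Omega\subset\R^N$ and a compact set $K\subset\Omega$, consider the eigenvalue problem
\begin{equation}\label{eq}
\begin{cases}
(-\Delta)^mu=\lambda u&\text{in }\Omega\setminus K,\\
u=\partial_nu=\dots=\partial_n^{m-1}u=0&\text{on }\partial K,
\end{cases}
\end{equation}
with either Dirichlet or Navier conditions on $\partial\Omega$. Felli and Romani \cite{FR} showed that the variation of a simple eigenvalue $\lambda_J$ is governed by a higher-order capacity of $K$. For instance, if $N>2m$, $0\in\Omega$, and $u_J$ is the normalized Dirichlet eigenfunction, then
\begin{equation}\label{FRexp}
\lambda_J(\Omega\setminus\varepsilon\mathcal K)=\lambda_J(\Omega)+\varepsilon^{N-2m}\big(u_J(0)^2\,\capp_{m,\R^N}(\mathcal K)+o(1)\big)\quad\text{as }\varepsilon\to0.
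\end{equation}
They also proved that the leading coefficient in their expansions is positive whenever $\mathcal K$ has positive measure. The shape of the hole enters \eqref{FRexp} only through its capacity. One would therefore like to know how small this capacity can be for a given volume, and which sets are extremal.

In the second-order case the picture is complete. Expansions like \eqref{FRexp} are found in \cite{Courtois,AFHL}. By a theorem of Szeg\H{o} \cite{Szego}, see also \cite{PS}, concentric balls have the least capacity among condensers with prescribed volumes. A sharp quantitative form is given in \cite{DMM}. The classical proof rests on Schwarz symmetrization.

For $m\geq2$ symmetrization does not preserve the energy space, see \cite{Cianchi}. Moreover, higher-order capacities lack the usual order properties. Li \cite{Li} recently proved that, in high dimensions, capacitary potentials may exceed the value $2$ and the capacity is not subadditive. The Sobolev inequality does bound the capacity from below by a power of the volume, see \cite{Mazya}, but with a constant which is not optimal. For fourth-order problems one can use the comparison method of Talenti \cite{Talenti}. It led to the proof of Rayleigh's conjecture for clamped plates in dimensions two and three \cite{Nad,AB}, and to a Saint-Venant inequality \cite{ABLL}. Dimensions four and five of Rayleigh's conjecture were treated by other means in \cite{Sur,DSZ}. Talenti's method relies on the monotonicity of the Laplacian of the extremal function, which fails for the capacitary potential of a ball when $m\geq3$. We are not aware of any earlier sharp isocapacitary inequality for $\capp_{m,\Omega}$ with $m\geq3$.

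Our first aim is to prove Szeg\H{o}'s theorem for all orders $m$, in the whole range $N>2m$ in which the capacity in $\R^N$ is nontrivial. The second is to deduce the optimal lower bound for the eigenvalue variation, for holes of arbitrary shape.

\paragraph{Notation} We denote by $B_R$ the ball of radius $R$ centred at $0$. For $0<a\leq\infty$, $B^a$ is the ball of volume $a$ centred at $0$, with $B^\infty=\R^N$. For a compact set $K$ and an open set $\Omega$ we put $K^*=\overline{B^{|K|}}$ and $\Omega^*=B^{|\Omega|}$. The Fraenkel asymmetry of $K$ is $\mathcal A(K)=\inf_{y}|K\triangle(y+K^*)|/|K|$. We write $\nabla^m=\Delta^{m/2}$ for even $m$ and $\nabla^m=\nabla\Delta^{(m-1)/2}$ for odd $m$, and set
\[
\cE(u)=\int_{\R^N}|\nabla^mu|^2,\qquad \theta=1-\frac{2m}N,\qquad \nu=\frac{N-2}2 .
\]

\subsection{The functional setting}

For any open set $\Omega\subseteq\R^N$ and any compact set $K\subset\Omega$, the capacity of the condenser $(K,\Omega)$ is
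\[
\capp_{m,\Omega}(K)=\inf\big\{\cE(f)\ \big|\ f\in C_0^\infty(\Omega),\ f=1\text{ in a neighbourhood of }K\big\}.
\]
For $N>2m$, let $\cD=D^{m,2}_0(\R^N)$ be the completion of $C^\infty_0(\R^N)$ in the norm $\cE^{1/2}$. The Sobolev inequalities
\begin{equation}\label{sob}
\|D^{m-k}u\|_{L^{2N/(N-2k)}(\R^N)}\leq C\,\cE(u)^{1/2},\qquad 0\leq k\leq m,
\end{equation}
hold in $\cD$. The infimum above is attained in the closure in $\cD$ of the admissible class by a unique function, the \emph{capacitary potential}. It equals $1$ a.e.\ on $K$ and $0$ a.e.\ outside $\Omega$.

For problem \eqref{eq} we follow the notation of \cite{FR}. The space $V^m(\Omega)$ is $H^m_0(\Omega)$ in the Dirichlet case. In the Navier case it consists of the $u\in H^m(\Omega)$ with $\Delta^ju=0$ on $\partial\Omega$ for $0\leq j<m/2$. The subspace $V^m_0(\Omega\setminus K)$ is the closure of the $C^m(\overline\Omega)$ functions in $V^m(\Omega)$ that vanish near $K$. The numbers $\lambda_j(\Omega\setminus K)$ are the eigenvalues of the form $\int_\Omega|\nabla^mu|^2$ on this subspace. For $u\in V^m(\Omega)$ one sets
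\[
\capp_{V^m,\Omega}(K,u)=\min\Big\{\int_\Omega|\nabla^mf|^2\ \Big|\ f-u\in V^m_0(\Omega\setminus K)\Big\}.
\]
Compact sets $K_\varepsilon$ \emph{concentrate} to a compact set $K_0$ if every neighbourhood of $K_0$ contains $K_\varepsilon$ for all small $\varepsilon$.

\subsection{Main results}

Our main result is the following. No regularity, boundedness or connectedness of $\Omega$ is required.

\begin{thm}[Condenser inequality]\label{T1}
Let $m\geq2$ and $N>2m$. Let $\Omega\subseteq\R^N$ be open and $K\subset\Omega$ be compact with $|K|>0$. Then
\begin{equation}\label{main}
\capp_{m,\Omega}(K)\geq\capp_{m,\Omega^*}(K^*).
\end{equation}
If equality holds, then there exists $y\in\R^N$ such that $K=y+K^*$ and $\Omega=y+\Omega^*$ up to sets of measure zero.
\end{thm}

In the whole space the optimal constant is explicit, and the inequality is stable.

\begin{thm}[Isocapacitary inequality]\label{T2}
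Let $m\geq2$ and $N>2m$. Every compact set $K\subset\R^N$ satisfies
\begin{equation}\label{iso}
\capp_{m,\R^N}(K)\geq S_{m,N}\,|K|^{\theta},\qquad S_{m,N}=|B_1|^{2m/N}N(N-2m)\prod_{k=1}^{m-1}(N-2k)^2,
\end{equation}
with equality for closed balls. If $|K_n|>0$ and $|K_n|^{-\theta}\capp_{m,\R^N}(K_n)\to S_{m,N}$, then $\mathcal A(K_n)\to0$.
\end{thm}

For $m=2$ a short adaptation of Talenti's method gives \eqref{main} in every dimension. We include it because it covers planar plates.

\begin{thm}[Biharmonic case]\label{T3}
If $m=2$, then \eqref{main} holds for all $N\geq2$, all open sets $\Omega$ of finite measure, and all compact sets $K\subset\Omega$ with $|K|>0$.
\end{thm}

Combining Theorem \ref{T2} with the asymptotic expansion of \cite{FR}, we identify the optimal small holes. These are not assumed to be rescalings of a fixed set, nor to shrink to a single point.

\begin{thm}[Optimal small holes]\label{T4}
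Let $m\geq2$, $N>2m$, and let $\Omega$ be a smooth bounded domain. Let $\lambda_J(\Omega)$ be a simple eigenvalue with Dirichlet or Navier conditions, and $u_J$ an $L^2$-normalized eigenfunction. Let $K_0\subset\Omega$ be a nonempty compact set with $\capp_{m,\Omega}(K_0)=0$ and $\mu:=\min_{K_0}|u_J|>0$. If compact sets $K_\varepsilon$ of positive measure concentrate to $K_0$, then
\begin{equation}\label{holes}
\liminf_{\varepsilon\to0}\frac{\lambda_J(\Omega\setminus K_\varepsilon)-\lambda_J(\Omega)}{|K_\varepsilon|^{1-2m/N}}\geq S_{m,N}\,\mu^2 .
\end{equation}
The quotient converges to $S_{m,N}\mu^2$ for balls centred at a minimum point of $|u_J|$ on $K_0$. Conversely, whenever it converges to $S_{m,N}\mu^2$, one has $\mathcal A(K_\varepsilon)\to0$.
\end{thm}

The proof of Theorem \ref{T1} makes no use of the sign or the regularity of an optimal potential $u$. We compare $u$ with the functions $u(r\varphi(\omega))$, where $r=|x|$, $\omega=x/|x|$, and $\varphi$ is a conformal map of $\Sp$ close to the identity. Averaged over $N$ directions, the second variation of every volume vanishes. The averaged second variation of $\cE$ is a Fourier multiplier on the cylinder $\R\times\Sp$, and the key point is that it is negative on all non-radial modes when $N>2m$. The remaining first-order term is removed by the choice of the origin. This proves radial symmetry for a penalized problem. A convexity property of the capacity of spherical condensers then removes the penalization.

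Averaging second variations over the conformal fields of the sphere is an idea from the theory of minimal submanifolds and harmonic maps \cite{LS,Xin}. The choice of the origin is a balancing argument as in \cite{Hersch}, and the existence proof follows the concentration-compactness scheme of \cite{Lions}.

Section \ref{S2} deals with spherical condensers and Section \ref{S3} with the second variation. Theorems \ref{T1}--\ref{T3} are proved in Section \ref{S4} and Theorem \ref{T4} in Section \ref{S5}. Section \ref{S6} lists some open questions. Except in Section \ref{S44}, we always assume $m\geq2$ and $N>2m$.

\section{Cylindrical coordinates and spherical condensers}\label{S2}

\subsection{The energy on the cylinder}

To a function $u$ on $\R^N$ we associate the function $v$ on $\R\times\Sp$ defined by
\[
u(r\omega)=r^{m-N/2}\,v(\log r,\omega).
\]
Let $v_\ell$ be its component along the spherical harmonics of degree $\ell$. Let $\hat v_\ell(\zeta)$ be the unitary Fourier transform of $v_\ell$ in the variable $t=\log r$. We write $\|\cdot\|$ for the norm of $L^2(\Sp)$ and put
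\[
z_\ell=\ell+\nu+i\zeta,\qquad \Pi_0=1,\qquad \Pi_k(z)=\prod_{j=0}^{k-1}|z+k-1-2j|^2,\qquad w(s)=s^{1-m-N/2}.
\]

\begin{lem}\label{Lcyl}
The map $u\mapsto v$ is an isomorphism of $\cD$ onto $H^m(\R\times\Sp)$, and
\begin{equation}\label{symbol}
\cE(u)=\sum_{\ell\geq0}\int_\R\Pi_m(z_\ell)\,\|\hat v_\ell(\zeta)\|^2\,d\zeta .
\end{equation}
If $u(x)=f(|x|^2)\in\cD$, then $f\in C^{m-1}(0,\infty)$, $f^{(k)}(s)=O(s^{(2m-N)/4-k})$ for $k<m$, and
\begin{equation}\label{radial}
\cE(u)=2^{2m-1}N|B_1|\int_0^\infty\frac{|f^{(m)}(s)|^2}{w(s)}\,ds .
\end{equation}
\end{lem}

\begin{proof}
If $Y$ is a spherical harmonic of degree $\ell$, then
\[
-\Delta(r^\sigma Y)=\big((\ell+\nu)^2-(\sigma+\nu)^2\big)r^{\sigma-2}Y.
\]
Iterating with $\sigma=m-N/2+i\zeta$ gives $(-\Delta)^m(r^\sigma Y)=\Pi_m(z_\ell)r^{\sigma-2m}Y$. By Plancherel's theorem, \eqref{symbol} holds for $u\in C_0^\infty(\R^N\setminus\{0\})$. These functions are dense in $\cD$, because cutting off a smooth function in $B_\delta$ costs an energy $O(\delta^{N-2m})$. Since $\nu-m+1>0$, the symbol $\Pi_m(z_\ell)$ is comparable to $(1+\ell^2+\zeta^2)^m$. This proves the first assertion.

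If $u$ is radial, then $v\in H^m(\R)$, which gives the regularity and the bounds for $f$. With $s=r^2$ we have $2^ms^mf^{(m)}=\prod_{k=0}^{m-1}(r\partial_r-2k)u$. On $v$ this operator acts with a symbol of squared modulus $\prod_k|m-N/2-2k+i\zeta|^2=\Pi_m(z_0)$. Hence
\[
\cE(u)=N|B_1|\int_0^\infty|2^ms^mf^{(m)}|^2r^{N-1-2m}\,dr,
\]
which is \eqref{radial}.
\end{proof}

\subsection{The capacity of spherical condensers}

Let $0<a<b\leq\infty$, and let $s_1<s_2$ be the squared radii of $B^a$ and $B^b$. We call $u=f(|x|^2)\in\cD$ an \emph{$(a,b)$-profile} if $f-1$ vanishes at $s_1$ together with its first $m-1$ derivatives and, in case $b<\infty$, the same is true of $f$ at $s_2$.

\begin{lem}\label{Lrad}
There is a unique $(a,b)$-profile $U_{a,b}$ of least energy. Let $c(a,b)=\cE(U_{a,b})$.
\begin{enumerate}
\item[(i)] Up to null sets, $\{U_{a,b}=1\}=B^a$ and $\{U_{a,b}\neq0\}=B^b$. Moreover $c(a,b)=\capp_{m,B^b}(\overline{B^a})$.
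\item[(ii)] $c(\lambda a,\lambda b)=\lambda^\theta c(a,b)$ for all $\lambda>0$, and $c(a,\infty)=S_{m,N}a^\theta$.
\item[(iii)] $c(a,\cdot)$ is strictly decreasing on $(a,\infty]$. On $(a,\infty)$ it is smooth, with $\partial_bc<0$ and $\partial_b^2c>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal P$ be the space of polynomials of degree at most $m-1$, with the scalar product $\int_{s_1}^{s_2}\pi\tilde\pi\, w\,ds$. This is finite also for $s_2=\infty$, because $N>2m$. Let $L(\pi)$ be the coefficient of $s^{m-1}$ in $\pi$, and let $q\in\mathcal P$ represent the functional $L$.

For every $(a,b)$-profile, integration by parts gives
\[
\int_{s_1}^{s_2}\pi f^{(m)}\,ds=(-1)^m(m-1)!\,L(\pi)\qquad\text{for all }\pi\in\mathcal P .
\]
When $s_2=\infty$, the boundary terms at infinity vanish by Lemma \ref{Lcyl}. Take $\pi=q$. The Cauchy--Schwarz inequality and \eqref{radial} yield
\[
\cE(u)\geq C_1L(q),\qquad C_1=2^{2m-1}N|B_1|\,((m-1)!)^2 .
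\]
Equality holds exactly when $f^{(m)}=(-1)^m(m-1)!\,qw\,\chi_{(s_1,s_2)}$. This condition is met by exactly one profile, namely
\[
f(s)=\int_{s_1}^{s_2}(\sigma-s)_+^{m-1}q(\sigma)w(\sigma)\,d\sigma .
\]
It equals $1$ for $s\leq s_1$ and $0$ for $s\geq s_2$, and is analytic and nonconstant in between. This gives the first part of (i).

Put $\mathbf p(s)=(1,s,\dots,s^{m-1})^T$, $\mathbf e=(0,\dots,0,1)^T$ and $G=\int_{s_1}^{s_2}\mathbf p\,\mathbf p^Tw\,ds$. Then
\begin{equation}\label{gram}
c(a,b)=C_1\,\mathbf e^TG^{-1}\mathbf e,\qquad q(s)=\mathbf e^TG^{-1}\mathbf p(s).
\end{equation}
In particular $c$ is continuous up to $b=\infty$, and smooth for $b<\infty$.

The capacitary potential of $(\overline{B^a},B^b)$ is radial by uniqueness, so it is an $(a,b)$-profile. Conversely, mollifications of $U_{a',b'}$ with $a<a'<b'<b$ are admissible for this capacity. The continuity of $c$ completes the proof of (i).

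The homogeneity in (ii) follows by scaling. For $s_1=1$ and $s_2=\infty$, reversing the order of the indices turns $G$ into the Cauchy matrix $\big((\kappa+i+k)^{-1}\big)_{0\leq i,k<m}$, where $\kappa=N/2-m$. By Cauchy's determinant formula,
\[
\mathbf e^TG^{-1}\mathbf e=\kappa\prod_{k=1}^{m-1}\frac{(\kappa+k)^2}{k^2}.
\]
This gives the value of $c(a,\infty)$.

To prove (iii), let $b<\infty$. Differentiating \eqref{gram}, we find
\[
\partial_{s_2}c=-C_1w(s_2)q(s_2)^2,\qquad \partial_{s_1}\big(q(s_2)\big)=w(s_1)\,q(s_1)\,\mathsf k(s_2),
\]
where $\mathsf k(s)=\mathbf p(s_1)^TG^{-1}\mathbf p(s)$ represents evaluation at $s_1$. The polynomials $q$ and $\mathsf k$ are orthogonal to all polynomials of degree at most $m-2$, for the positive weights $w$ and $(s-s_1)w$ respectively. Hence each of them has $m-1$ simple zeros in $(s_1,s_2)$. Since $L(q)>0$ and $\mathsf k(s_1)>0$, it follows that $q(s_2)>0$, and that $q(s_1)$ and $\mathsf k(s_2)$ both have the sign $(-1)^{m-1}$. Therefore $\partial_bc<0$ and $\partial_a\partial_bc<0$.

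Finally, $\partial_bc$ is homogeneous of degree $\theta-1<0$. Euler's identity gives
\[
b\,\partial_b^2c=(\theta-1)\,\partial_bc-a\,\partial_a\partial_bc>0.\qedhere
\]
\end{proof}

\section{Conformal deformations of spheres}\label{S3}

\subsection{An algebraic inequality}

The sign of the second variation will be determined by the next lemma.

\begin{lem}\label{Lalg}
If $m\geq2$, $z\in\mathbb C$ and $|z|>m-1$, then $\Pi_m(z)>\big(|z|^2-m(m-1)\big)\Pi_{m-1}(z)$.
\end{lem}

\begin{proof}
Put $\rho=|z|^2$, $f_0=\rho$, and $f_k=\Pi_k(z)/\Pi_{k-1}(z)$ for $1\leq k\leq m$. We show by induction that $f_k\geq\rho-k(k-1)$, with strict inequality for $k\geq2$. For $k=0,1$ equality holds.

Let $2\leq k\leq m$, and set
\[
\alpha=k-1,\qquad\gamma=k-2,\qquad x=\rho-\alpha^2,\qquad y=\rho-\gamma^2,
\]
so that $0<x<y$ and $y-x=\alpha+\gamma$. From the definition of $\Pi_k$, with $\zeta=\operatorname{Im}z$,
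\[
f_k=f_{k-2}\,\frac{|z^2-\alpha^2|^2}{|z^2-\gamma^2|^2}=f_{k-2}\,\frac{x^2+4\alpha^2\zeta^2}{y^2+4\gamma^2\zeta^2}\geq f_{k-2}\,\frac{x^2}{y^2}\geq(y+\gamma)\frac{x^2}{y^2}.
\]
The first inequality holds because $\alpha y\geq\gamma x$, and the second is the induction hypothesis. Now
\[
(y+\gamma)x^2-(x-\alpha)y^2=(y-x)(\alpha y-\gamma x)>0 .
\]
Hence $f_k>x-\alpha=\rho-k(k-1)$.
\end{proof}

\subsection{The averaged second variation}

For $j=1,\dots,N$, let $X_j=e_j-\omega_j\omega$ be the gradient on $\Sp$ of the coordinate function $\omega_j$, and let $\varphi_{j,\tau}$ be its flow. As differential operators, these fields satisfy $\sum_jX_j^2=\Delta_{\Sp}$. We define
\[
u_{j,\tau}(r\omega)=u\big(r\varphi_{j,\tau}(\omega)\big),\qquad E_{j,\tau}=\{r\omega\mid r\varphi_{j,\tau}(\omega)\in E\}.
\]
The level sets of $u_{j,\tau}$ are thus the deformations of the level sets of $u$.

\begin{lem}\label{Lvol}
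If $|E|<\infty$, then $\tau\mapsto|E_{j,\tau}|$ is smooth, and
\[
\frac{d}{d\tau}\Big|_{\tau=0}|E_{j,\tau}|=(N-1)\int_E\frac{x_j}{|x|}\,dx,\qquad\sum_{j=1}^N\frac{d^2}{d\tau^2}\Big|_{\tau=0}|E_{j,\tau}|=0 .
\]
\end{lem}

\begin{proof}
We have $|E_{j,\tau}|=\int_E\mathsf J_{j,\tau}(x/|x|)\,dx$, where $\mathsf J_{j,\tau}$ is the Jacobian of $\varphi_{j,-\tau}$. Its first two derivatives at $\tau=0$ are $X_j^*1$ and $(X_j^*)^21$, where $X_j^*$ is the formal adjoint in $L^2(\Sp)$. Now $X_j^*1=-\Delta_{\Sp}\omega_j=(N-1)\omega_j$, and $\sum_j(X_j^*)^21=\Delta_{\Sp}1=0$.
\end{proof}

\begin{prop}\label{Pvar}
For every $u\in\cD$, the functions $u_{j,\tau}$ belong to $\cD$ and $\tau\mapsto\cE(u_{j,\tau})$ is smooth. If $u$ is not radial, then
\[
\sum_{j=1}^N\frac{d^2}{d\tau^2}\Big|_{\tau=0}\cE(u_{j,\tau})<0 .
\]
\end{prop}

\begin{proof}
In cylindrical coordinates $\cE(u)=\int_{\R\times\Sp}|\mathcal Lv|^2$, where $\mathcal L$ is a differential operator of order $m$ with smooth coefficients independent of $t$. The deformation replaces $v(t,\omega)$ by $v(t,\varphi_{j,\tau}(\omega))$. After a change of variables, $\cE(u_{j,\tau})$ becomes the integral of a quadratic form in the derivatives of $v$ of order at most $m$. Its coefficients are smooth in $(\tau,\omega)$ and independent of $t$. This proves the first assertion. It also shows that the sum in the statement, which we call $\mathcal Q(u)$, is a continuous quadratic form on $\cD$.

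Suppose first that $v$ is a finite sum of products of functions in $C_0^\infty(\R)$ and spherical harmonics. Writing $\cE(\cdot,\cdot)$ for the bilinear form of $\cE$, we have
\begin{equation}\label{Q}
\tfrac12\mathcal Q(u)=\sum_{j=1}^N\cE(X_ju)+\cE(u,\Delta_{\Sp}u).
\end{equation}
The form $\mathcal Q$ is invariant under the orthogonal group, and spherical harmonics of different degrees carry inequivalent irreducible representations. So $\mathcal Q$ has no cross terms between different degrees. It vanishes on degree $0$.

Let $Y$ be a spherical harmonic of degree $\ell\geq1$, and $H$ the homogeneous harmonic polynomial extending it. Put $A=\ell+\nu$ and $C_\ell=\ell(\ell+N-2)$. On the sphere,
\[
X_jY=\partial_jH-\ell\,\omega_jY,\qquad \omega_jY=\frac{1}{2A}\,\partial_jH+(\text{a harmonic of degree }\ell+1).
\]
Thus $X_jY=Y_j^-+Y_j^+$, where $Y_j^\pm$ has degree $\ell\pm1$ and $Y_j^-=\frac{A+\nu}{2A}\partial_jH$. Since $\sum_j\|X_jY\|^2=C_\ell\|Y\|^2$ and $\sum_j\|\partial_jH\|^2=2A\ell\|Y\|^2$, we obtain
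\[
\sum_{j=1}^N\|Y_j^\pm\|^2=C_\ell\,\frac{A\mp\nu}{2A}\,\|Y\|^2 .
\]
By \eqref{symbol}, the symbol of \eqref{Q} in degree $\ell$ is therefore
\[
C_\ell\Big(\frac{A-\nu}{2A}\,\Pi_m(z_\ell+1)+\frac{A+\nu}{2A}\,\Pi_m(z_\ell-1)-\Pi_m(z_\ell)\Big).
\]
We have $\Pi_m(z\pm1)=|z\pm m|^2\Pi_{m-1}(z)$ and $|z_\ell\pm m|^2=|z_\ell|^2+m^2\pm2Am$. Hence the symbol equals $-C_\ell\,\Xi(z_\ell)$, where
\[
\Xi(z)=\Pi_m(z)-\big(|z|^2+m^2-2\nu m\big)\Pi_{m-1}(z).
\]
The assumption $N\geq2m+1$ means $2\nu\geq2m-1$, that is, $m^2-2\nu m\leq-m(m-1)$. Moreover $|z_\ell|\geq N/2>m$ for $\ell\geq1$. By Lemma \ref{Lalg}, $\Xi(z_\ell)>0$ for all $\ell\geq1$ and all $\zeta\in\R$.

The functions $v$ considered so far are dense in $H^m(\R\times\Sp)$. By the continuity of $\mathcal Q$ and Fatou's lemma,
\[
\mathcal Q(u)\leq-2\sum_{\ell\geq1}C_\ell\int_\R\Xi(z_\ell)\,\|\hat v_\ell(\zeta)\|^2\,d\zeta\qquad\text{for all }u\in\cD .
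\]
The right-hand side is negative unless $u$ is radial.
\end{proof}

\section{The isocapacitary inequalities}\label{S4}

\subsection{A penalized problem}

Fix $\beta\geq0$. For $u\in\cD$ and $a>0$ we set
\[
\sa(u)=|\{u=1\}|,\qquad\sbb(u)=|\{u\neq0\}|,\qquad\cF(u)=\cE(u)+\beta\,\sbb(u),
\]
\begin{equation}\label{pen}
F(a)=\inf\{\cF(u)\mid u\in\cD,\ \sa(u)\geq a\}.
\end{equation}
For $\beta=0$ the term $\beta\,\sbb(u)$ is understood to be zero. We put $F(a)=0$ for $a\leq0$.

By \eqref{sob}, $\cE(u)\geq c_0\,\sa(u)^\theta$ for some $c_0>0$. Thus $\sa(u)$ is finite, and $F(a)>0$ for $a>0$. The dilation $u\mapsto u(\lambda^{-1/N}\cdot)$ multiplies $\sa$ and $\sbb$ by $\lambda$, and $\cE$ by $\lambda^\theta$. Hence, for $a>0$,
\[
F(\lambda a)\leq\lambda^\theta F(a)\quad\text{if }\lambda<1,\qquad F(\lambda a)\leq\lambda F(a)-(\lambda-\lambda^\theta)c_0a^\theta\quad\text{if }\lambda>1 .
\]
It follows that $F$ is continuous on $\R$ and strictly increasing on $[0,\infty)$, and that $F(a)/a$ is strictly decreasing. In particular,
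\begin{equation}\label{subadd}
F(a)<F(a')+F(a-a')\qquad\text{for }0<a'<a .
\end{equation}

\begin{prop}\label{Pex}
Up to translations and a subsequence, every minimizing sequence for \eqref{pen} converges in $\cD$ to a minimizer $u$. Every minimizer satisfies $\sa(u)=a$.
\end{prop}

\begin{proof}
Let $(u_n)$ be a minimizing sequence. It is bounded in $\cD$.

\textbf{Step 1 (Nonvanishing).} Let $p=2N/(N-2m)$ and $\eta_n=\sup_Q\|u_n\|_{L^1(Q)}$, where $Q$ runs over the cubes of the unit lattice. By the Sobolev--Poincar\'e inequality, there are polynomials $\pi_Q$ of degree less than $m$ such that
\[
\|u_n-\pi_Q\|_{L^p(Q)}\leq C\|D^mu_n\|_{L^2(Q)},\qquad\|\pi_Q\|_{L^\infty(Q)}\leq C\eta_n .
\]
If $C\eta_n\leq1/2$, then $|\{u_n=1\}\cap Q|^{2/p}\leq 4C^2\|D^mu_n\|^2_{L^2(Q)}$. Also $|\{u_n=1\}\cap Q|\leq\eta_n$. Summing over $Q$ gives $a\leq C'\eta_n^{1-2/p}\cE(u_n)$. So $\eta_n$ is bounded away from zero. After translating and passing to a subsequence, $u_n\rightharpoonup u\neq0$ in $\cD$, and $u_n\to u$ in $H^{m-1}_{\rm loc}$ and a.e.

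\textbf{Step 2 (Compactness).} Let $\chi\in C_0^\infty(B_2)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ in $B_1$. Put $\chi_R=\chi(\cdot/R)$ and $g_n=(1-\chi_R)u_n$. By a.e.\ convergence,
\[
\liminf_n\sa(g_n)\geq a-\limsup_n|\{u_n=1\}\cap B_{2R}|\geq a-\sa(u).
\]
The commutator $[\nabla^m,\chi_R]u_n$ converges in $L^2$ to $[\nabla^m,\chi_R]u$. The norm of the latter is at most
\[
C\sum_{k=1}^mR^{-k}\|D^{m-k}u\|_{L^2(B_{2R}\setminus B_R)},
\]
which tends to $0$ as $R\to\infty$, by H\"older's inequality and \eqref{sob}.

For a measurable set $E$, let $\cF(u;E)=\int_E|\nabla^mu|^2+\beta|\{u\neq0\}\cap E|$. Then $\cF(u;B_R)\leq\liminf_n\cF(u_n;B_R)$, and therefore
\[
F(a-\sa(u))\leq\liminf_n\cF(g_n)\leq\limsup_n\cF(u_n;\R^N\setminus B_R)+\delta_R\leq F(a)-\cF(u;B_R)+\delta_R,
\]
where $\delta_R\to0$ as $R\to\infty$. Hence
\begin{equation}\label{split}
\cF(u)+F(a-\sa(u))\leq F(a).
\end{equation}
Since $\cF(u)>0$, this excludes $\sa(u)=0$. Since $\cF(u)\geq F(\sa(u))$, the case $0<\sa(u)<a$ is excluded by \eqref{subadd}. Thus $\sa(u)\geq a$, and $u$ is a minimizer by \eqref{split}.

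Both terms of $\cF$ are lower semicontinuous along the sequence. So $\cE(u_n)\to\cE(u)$, and the convergence is strong. The last assertion follows from the strict monotonicity of $F$.
\end{proof}

\subsection{Symmetry of minimizers}

\begin{prop}\label{Psym}
Every minimizer of \eqref{pen} is a translate of $U_{a,b_1}$ for some $b_1\in(a,\infty]$.
\end{prop}

\begin{proof}
Let $u$ be a minimizer and $E=\{u=1\}$, so that $|E|=a$.

\textbf{Step 1 (Choice of the origin).} The function $y\mapsto\int_E(|x-y|-|x|)\,dx$ is of class $C^1$ and tends to $+\infty$ as $|y|\to\infty$. We translate one of its minimum points to the origin. Then
\begin{equation}\label{center}
\int_E\frac{x_j}{|x|}\,dx=0,\qquad j=1,\dots,N.
\end{equation}

\textbf{Step 2 (Radial symmetry).} Let $\lambda_j(\tau)=a/|E_{j,\tau}|$. By Lemma \ref{Lvol} and \eqref{center},
\[
\lambda_j(0)=1,\qquad\lambda_j'(0)=0,\qquad\sum_j\lambda_j''(0)=0 .
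\]
The function $u_{j,\tau}(\lambda_j(\tau)^{-1/N}\cdot)$ is admissible in \eqref{pen}. Hence the smooth function
\[
\Phi_j(\tau)=\lambda_j(\tau)^\theta\,\cE(u_{j,\tau})+\beta\,\lambda_j(\tau)\,\sbb(u_{j,\tau})
\]
has a minimum at $\tau=0$. If $\beta>0$, Lemma \ref{Lvol} applies also to the set $\{u\neq0\}$. Summing over $j$, all the volume terms cancel, and we get
\[
0\leq\sum_{j=1}^N\Phi_j''(0)=\sum_{j=1}^N\frac{d^2}{d\tau^2}\Big|_{\tau=0}\cE(u_{j,\tau}).
\]
By Proposition \ref{Pvar}, $u$ is radial, say $u(x)=f(|x|^2)$.

\textbf{Step 3 (Identification).} The set $\{f=1\}$ has positive measure, and it is bounded by Lemma \ref{Lcyl}. Let $s_1$ be its largest accumulation point. Let $s_2$ be the smallest accumulation point of $\{f=0\}$ larger than $s_1$, with $s_2=\infty$ if there is none. Let $a_1<b_1$ be the volumes of the balls with squared radii $s_1$ and $s_2$.

By Rolle's theorem, the first $m-1$ derivatives of $f$ vanish at $s_1$, and also at $s_2$ if it is finite. So $u$ is an $(a_1,b_1)$-profile. Up to null sets, $E\subset B^{a_1}$ and $u\neq0$ in $B^{b_1}\setminus B^{a_1}$. Consequently
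\[
a\leq a_1,\qquad\cE(u)\geq c(a_1,b_1),\qquad\sbb(u)\geq a+b_1-a_1 .
\]
Let $\lambda=a/a_1\leq1$. The function $U_{a,\lambda b_1}$ is admissible, and Lemma \ref{Lrad} gives
\[
\cF(U_{a,\lambda b_1})=\lambda^\theta c(a_1,b_1)+\beta\big(a+\lambda(b_1-a_1)\big)\leq\lambda^\theta c(a_1,b_1)+\beta\,\sbb(u)\leq\cF(u).
\]
Since $u$ is a minimizer, $\lambda=1$ and $\cE(u)=c(a,b_1)$. By the uniqueness in Lemma \ref{Lrad}, $u=U_{a,b_1}$.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $a=|K|$ and $b=|\Omega|$. Since $\Omega\setminus K$ is open and nonempty, $a<b\leq\infty$. Choose
\[
\beta=-\partial_bc(a,b)>0\quad\text{if }b<\infty,\qquad\beta=0\quad\text{if }b=\infty .
\]
By Lemma \ref{Lrad}(iii), the function $b_1\mapsto\cF(U_{a,b_1})=c(a,b_1)+\beta b_1$ attains its minimum on $(a,\infty]$ only at $b_1=b$. By Propositions \ref{Pex} and \ref{Psym}, the minimizers of \eqref{pen} are then exactly the translates of $U_{a,b}$.

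The capacitary potential $W$ of $(K,\Omega)$ satisfies $\sa(W)\geq a$ and $\sbb(W)\leq b$. Therefore
\[
\capp_{m,\Omega}(K)+\beta b\geq\cF(W)\geq F(a)=c(a,b)+\beta b,
\]
and \eqref{main} follows from Lemma \ref{Lrad}(i).

If equality holds, then $W$ is a minimizer, so $W=U_{a,b}(\cdot-y)$ for some $y$. Up to null sets, $K\subset y+B^a$ and $y+B^b\subset\Omega$. Comparing the measures, or using $B^b=\R^N$ if $b=\infty$, we see that both inclusions are equalities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Inequality \eqref{iso}, with equality for balls, follows from Theorem \ref{T1} and Lemma \ref{Lrad}.

For the last statement we may assume $|K_n|=1$ by scaling. The potentials $W_n$ of $K_n$ form a minimizing sequence for \eqref{pen} with $a=1$ and $\beta=0$. Hence every subsequence has a further subsequence which, after translations, converges in $\cD$ to $U=U_{1,\infty}$. For $0<\delta<1$,
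\[
|K_n\setminus B^1|\leq|\{|W_n-U|>\delta\}|+|\{0<|U-1|\leq\delta\}| .
\]
The first term tends to $0$ as $n\to\infty$ by \eqref{sob}, and the second tends to $0$ as $\delta\to0$. Since $|K_n|=|B^1|$, we conclude that $|K_n\triangle B^1|\to0$.
\end{proof}

\subsection{The biharmonic case: Proof of Theorem \ref{T3}}\label{S44}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $a=|K|$ and $b=|\Omega|$. Let $I(V)$ be the perimeter of $B^V$, and let $h$ be a function on $[a,b]$ with $h'=-I^{-2}$ and zero mean.

Take $u\in C_0^\infty(\Omega)$ with $u=1$ near $K$. For $0<t<1$ set $V(t)=|\{u>t\}|\in[a,b]$. By Sard's theorem, the coarea formula, and the Cauchy--Schwarz and isoperimetric inequalities, for a.e.\ $t\in(0,1)$ we have
\[
I(V(t))^2\leq|V'(t)|\int_{\{u=t\}}|\nabla u|=|V'(t)|\int_{\{u>t\}}(-\Delta u).
\]
Define $H(t)=\int_0^t|V'|\,I(V)^{-2}$ on $[0,1]$, and extend it by constants to $\R$. Dividing the last inequality by $I(V(t))^2$ and integrating gives $1\leq\int(-\Delta u)H(u)$. Since $\Delta u$ has zero integral and is supported in $\Omega\setminus K$,
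\begin{equation}\label{dual}
1\leq\|\Delta u\|_2\ \min_{\kappa\in\R}\|H(u)-\kappa\|_{L^2(\Omega\setminus K)} .
\end{equation}
By \cite{Ryff}, there is a measure-preserving map $\varrho:\Omega\setminus K\to(a,b)$ such that $u$ is a.e.\ a nonincreasing function of $\varrho$. If $u(x)<t<u(y)$ with $0<t<1$, then $\varrho(y)\leq V(t)\leq\varrho(x)$. Since $h\circ V$ is nondecreasing, with derivative $H'$ a.e., this gives
\[
|H(u(x))-H(u(y))|\leq|h(\varrho(x))-h(\varrho(y))|\qquad\text{for a.e. }x,y\in\Omega\setminus K .
\]
Squaring and integrating in $x$ and $y$, we find that the minimum in \eqref{dual} is at most $\|h\|_{L^2(a,b)}$. Hence $\capp_{2,\Omega}(K)\geq\|h\|_{L^2(a,b)}^{-2}$.

The potential $U\in H^2_0(\Omega^*)$ of $(K^*,\Omega^*)$ is radial, and it is biharmonic in the shell $\Omega^*\setminus K^*$. The function $\tilde h(x)=h(|B_{|x|}|)$ is harmonic there, and both $\Delta U$ and $\tilde h$ have zero mean in the shell. So $\Delta U$ is a multiple of $\tilde h$ in the shell, and it vanishes elsewhere. Integration by parts gives $\int_{\Omega^*\setminus K^*}(-\Delta U)\tilde h=1$. Thus $\capp_{2,\Omega^*}(K^*)=\|h\|_{L^2(a,b)}^{-2}$.
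\end{proof}

\section{Optimal small holes: Proof of Theorem \ref{T4}}\label{S5}

Let $\mathsf c_\varepsilon=\capp_{V^m,\Omega}(K_\varepsilon,u_J)$, and let $W_\varepsilon$ be the corresponding minimizer. We use two results of Felli and Romani \cite[Theorem 1.2 and Lemma 3.3]{FR}. Suppose that $\Omega$ is smooth and bounded, $N\geq2m$, $\lambda_J(\Omega)$ is simple, and $K_\varepsilon$ concentrates to a compact set of zero $V^m$-capacity. Then, for both boundary conditions,
\begin{equation}\label{FR2}
\lambda_J(\Omega\setminus K_\varepsilon)-\lambda_J(\Omega)=(1+o(1))\,\mathsf c_\varepsilon,\qquad\|W_\varepsilon\|^2_{H^{m-1}(\Omega)}=o(\mathsf c_\varepsilon).
\end{equation}
These apply here, because the $V^m$-capacity of $K_0$ does not exceed $\capp_{m,\Omega}(K_0)=0$.

\begin{proof}[Proof of Theorem \ref{T4}]
Fix $\delta>0$. Choose $\psi\in C_0^\infty(\Omega)$ with $\psi=1/u_J$ near $K_0$ and $|\psi|\leq(1+\delta)/\mu$. For small $\varepsilon$, the function $\psi u_J$ equals $1$ near $K_\varepsilon$, and $\psi(W_\varepsilon-u_J)\in H^m_0(\Omega\setminus K_\varepsilon)$. Hence $\psi W_\varepsilon$ lies in the closure of the admissible class for $\capp_{m,\R^N}(K_\varepsilon)$. By the Leibniz rule and \eqref{FR2},
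\[
\capp_{m,\R^N}(K_\varepsilon)^{1/2}\leq\|\psi\|_\infty\,\mathsf c_\varepsilon^{1/2}+C_\psi\|W_\varepsilon\|_{H^{m-1}(\Omega)}\leq\Big(\frac{1+\delta}\mu+o(1)\Big)\mathsf c_\varepsilon^{1/2}.
\]
Since $\delta$ is arbitrary, we obtain
\[
\lambda_J(\Omega\setminus K_\varepsilon)-\lambda_J(\Omega)\geq(\mu^2-o(1))\,\capp_{m,\R^N}(K_\varepsilon).
\]
Now \eqref{holes} follows from \eqref{iso}. If the quotient in \eqref{holes} converges to $S_{m,N}\mu^2$, then $|K_\varepsilon|^{-\theta}\capp_{m,\R^N}(K_\varepsilon)\to S_{m,N}$. In that case $\mathcal A(K_\varepsilon)\to0$ by Theorem \ref{T2}.

Finally, let $K_\varepsilon=x_0+\overline{B_\varepsilon}$, where $x_0\in K_0$ and $|u_J(x_0)|=\mu$. Let $\eta\in C_0^\infty(\R^N)$ equal $1$ near $\overline{B_1}$. The function $u_J\,\eta((\cdot-x_0)/\varepsilon)$ is admissible for $\mathsf c_\varepsilon$ when $\varepsilon$ is small, and gives
\[
\mathsf c_\varepsilon\leq\varepsilon^{N-2m}\big(\mu^2\cE(\eta)+o(1)\big).
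\]
Taking the infimum over $\eta$, we get $\limsup_{\varepsilon\to0}|K_\varepsilon|^{-\theta}\mathsf c_\varepsilon\leq S_{m,N}\mu^2$. Together with \eqref{FR2} and \eqref{holes}, this concludes the proof.
\end{proof}

\section{Open problems}\label{S6}

\paragraph{Small dimensions.} For $m\geq3$ and $N\leq2m$, condensers of finite measure still have positive capacity, but we have not proved \eqref{main}. The restriction is intrinsic to our deformation: for $N\leq2m$ the function $\Xi(z_\ell)$ is negative at $\zeta=0$ for large $\ell$. Theorem \ref{T3} suggests that the inequality nevertheless remains true.

\paragraph{Quantitative stability.} Theorem \ref{T2} gives no rate for the asymmetry. By analogy with \cite{DMM}, we expect the deficit in \eqref{iso} to control $|K|^\theta\mathcal A(K)^2$.

\paragraph{Holes on the nodal set.} If $u_J$ vanishes at the concentration point, the leading coefficient found in \cite{FR} is the capacity of the hole relative to a homogeneous polynomial. Our deformations do not preserve such data, and the optimal shapes in this case are unknown to us.

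\begin{thebibliography}{99}\small
\bibitem{AFHL} L. Abatangelo, V. Felli, L. Hillairet, C. L\'ena, Spectral stability under removal of small capacity sets and applications to Aharonov--Bohm operators, \emph{J. Spectr. Theory} 9 (2019), 379--427.
\bibitem{AB} M. S. Ashbaugh, R. D. Benguria, On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions, \emph{Duke Math. J.} 78 (1995), 1--17.
\bibitem{ABLL} M. S. Ashbaugh, D. Bucur, R. S. Laugesen, R. Leylekian, Fourth order Saint-Venant inequalities: maximizing compliance and mean deflection among clamped plates, \emph{Comm. Math. Phys.} 406 (2025), article 256.
\bibitem{Cianchi} A. Cianchi, Second-order derivatives and rearrangements, \emph{Duke Math. J.} 105 (2000), 355--385.
\bibitem{Courtois} G. Courtois, Spectrum of manifolds with holes, \emph{J. Funct. Anal.} 134 (1995), 194--221.
\bibitem{DSZ} G. Dai, Y. Sun, Y. Zhang, Rayleigh's conjecture for clamped plates in dimensions four and five, arXiv:2611.29957.
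\bibitem{DMM} G. De Philippis, M. Marini, E. Mukoseeva, The sharp quantitative isocapacitary inequality, \emph{Rev. Mat. Iberoam.} 37 (2021), 2191--2228.
\bibitem{FR} V. Felli, G. Romani, Perturbed eigenvalues of polyharmonic operators in domains with small holes, arXiv preprint, October 2022.
\bibitem{Hersch} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, \emph{C. R. Acad. Sci. Paris S\'er. A} 270 (1970), 1645--1648.
\bibitem{LS} H. B. Lawson, J. Simons, On stable currents and their application to global problems in real and complex geometry, \emph{Ann. of Math.} 98 (1973), 427--450.
\bibitem{Li} H. Li, Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity, arXiv:2611.39554.
\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 1, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 109--145.
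\bibitem{Mazya} V. Maz'ya, \emph{Sobolev Spaces with Applications to Elliptic Partial Differential Equations}, 2nd ed., Springer, 2011.
\bibitem{Nad} N. S. Nadirashvili, Rayleigh's conjecture on the principal frequency of the clamped plate, \emph{Arch. Rational Mech. Anal.} 129 (1995), 1--10.
\bibitem{PS} G. P\'olya, G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.
\bibitem{Ryff} J. V. Ryff, Measure preserving transformations and rearrangements, \emph{J. Math. Anal. Appl.} 31 (1970), 449--458.
\bibitem{Sur} D. Suragan, Rayleigh's conjecture in dimensions four and five, arXiv:2611.11250.
\bibitem{Szego} G. Szeg\H{o}, \"Uber einige Extremalaufgaben der Potentialtheorie, \emph{Math. Z.} 31 (1930), 583--593.
\bibitem{Talenti} G. Talenti, On the first eigenvalue of the clamped plate, \emph{Ann. Mat. Pura Appl.} 129 (1981), 265--280.
\bibitem{Xin} Y. L. Xin, Some results on stable harmonic maps, \emph{Duke Math. J.} 47 (1980), 609--613.
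\end{thebibliography}

\end{document}
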